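\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\U{{\mathbb U}}
\def\Qb{{\overline{\mathbb Q}}}
\def\cO{{\mathcal O}}
\def\oL{{\overline L}}
\def\oM{{\overline M}}
\def\sa{{\mathrm{sa}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Stab}{Stab}

\title{Endomorphisms of $\P^N$ with many preperiodic subvarieties}
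\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an endomorphism of $\P^N_\C$ of degree $>1$, and let $Z$ be an irreducible family of subvarieties whose preperiodic members are Zariski dense. We prove that only finitely many members pass through a general point of the variety $Y$ swept out by $Z$, and that $Z$ is preperiodic if and only if $Y$ is. Consequently, a family of hypersurfaces with dense periodic members has dimension at most one and is invariant under an iterate of $F$. This extends a theorem of Zhong from regular polynomial endomorphisms of the plane to all polarized endomorphisms, and answers the degree stabilization question of Xie and Zhong positively in codimension one.

We also show that invariance fails in every codimension $\geq 2$, and that the question has a negative answer in every codimension $\geq 3$. The main tool is a modular law for points of small height.
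\end{abstract}

\maketitle

\section{Introduction}

The Dynamical Manin--Mumford problem asks which subvarieties contain a Zariski dense set of preperiodic points of a polarized endomorphism. Zhang \cite{Zha95} conjectured that only the preperiodic ones do. Ghioca, Tucker and Zhang \cite{GTZ11} found counterexamples coming from complex multiplication, and the corrected conjecture \cite{GT21} is open even on $\P^2$. It is known for split maps of $(\P^1)^n$ \cite{GNY18} and, under a condition at infinity, for regular polynomial endomorphisms of $\A^2$ \cite{DFR}. The relative version of DeMarco and Mavraki \cite{DM24} was recently proved for non-exceptional split maps by Ji and Xie \cite{JX26}. We study the problem in which points are replaced by subvarieties.

\subsection{Families of Periodic Subvarieties}
Varieties, curves and hypersurfaces are irreducible and reduced. Let $F$ be an endomorphism of $\P^N_\C$ of degree $d\geq2$.

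A \emph{family} of $D$-dimensional subvarieties is a closed subvariety $Z$ of a Chow variety of $D$-cycles in $\P^N$ whose general point $z$ is the cycle of a subvariety $V_z$. These $V_z$ are the \emph{members} of $Z$, and the closure of their union is the \emph{sweep} of $Z$. We write $F(Z)$ for the family whose general member is $F(V_z)$ with its reduced structure. We call $Z$ \emph{preperiodic} if $F^a(Z)=F^b(Z)$ for some $b>a\geq0$, and \emph{periodic} if one can take $a=0$.

If $F^n(Z)=Z$, then $\deg F^n(V)=\deg V$ for a general member $V$. Moreover $F^n_*Z=d^{nD}Z$ by continuity, so $F^n$ maps the support of \emph{every} cycle of $Z$ onto the support of a cycle of $Z$.

Building on work of Xie \cite{Xie24}, Zhong proved the following.

\begin{thm}[{\cite[Theorem 1.3]{Zho25}}]\label{thm:zhong}
If $F$ is a regular polynomial endomorphism of $\P^2$, then every family of curves with Zariski dense periodic members is periodic.
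\end{thm}

The proof analyzes periodic branches along the totally invariant line at infinity, which most endomorphisms do not have. The same paper records a question that arose in a discussion with Xie.

\begin{question}[{\cite[Question 1.8]{Zho25}}]\label{q:degree}
Let $F$ and $N$ be arbitrary, and let $Z$ be a family with Zariski dense periodic members. Is there $n\geq1$ such that $\deg F^n(V)=\deg V$ for a general member $V$?
\end{question}

A positive answer is deduced in \cite[Theorem 1.11]{Zho25} from the Dynamical Manin--Mumford Conjecture on powers of $\P^N$ together with a ``general type'' hypothesis. In another direction, Gauthier and Taflin \cite{GT26} show that for a \emph{general} $F$ the proper positive-dimensional preperiodic subvarieties of bounded degree lie in a proper closed subset, and that there are none if $N=2$. Our results are unconditional and concern every $F$.

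\subsection{Main Result}

\begin{thm}\label{thm:main}
Let $F$ be an endomorphism of $\P^N_\C$ of degree $>1$. Let $Z$ be a family of $D$-dimensional subvarieties with Zariski dense preperiodic members, and let $Y$ be its sweep. Then:
\begin{enumerate}
\item $\dim Y=D+\dim Z$;
\item $Z$ is preperiodic if and only if $Y$ is preperiodic;
\item if $Y$ is preperiodic and the periodic members are Zariski dense, then $Z$ is periodic.
\end{enumerate}
\end{thm}

By (1) we always have $\dim Z\leq N-D$. In case of equality $Y=\P^N$, so the condition on $Y$ is automatic. Every polarized endomorphism of a projective variety $X$ extends to a projective space containing $X$ \cite[Corollary 2.2]{Fak03}, and a positive-dimensional family of hypersurfaces of $X$ sweeps out $X$. We therefore obtain the following.

\begin{cor}\label{cor:hyp}
Let $F$ be a polarized endomorphism of a complex projective variety $X$. A family of hypersurfaces of $X$ with Zariski dense preperiodic (resp.\ periodic) members has dimension at most one and is preperiodic (resp.\ periodic).
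\end{cor}

Thus Theorem \ref{thm:zhong} holds for all endomorphisms, in all dimensions, and with a preperiodic counterpart. We also extend the description of maps with many periodic curves that underlies \cite[Theorem 1.7]{Zho25}.

\begin{thm}\label{thm:class}
For an endomorphism $F$ of $\P^N_\C$ of degree $>1$, the following are equivalent:
\begin{enumerate}
\item $F$ has infinitely many preperiodic hypersurfaces of bounded degree;
\item $F$ has infinitely many periodic hypersurfaces of bounded degree;
\item there is a periodic one-dimensional family of hypersurfaces.
\end{enumerate}
A family as in \textup{(3)} is a curve of geometric genus at most one.
\end{thm}

For $N=2$, a family as in (3) is a pencil or defines a web, so an iterate of $F$ belongs to the lists of \cite{DJ08} and \cite{FP15}.

\subsection{Degree Stabilization in Higher Codimension}
Corollary \ref{cor:hyp} does not extend to any other codimension, and Question \ref{q:degree} has a negative answer in general.

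\begin{thm}\label{thm:counter}
Let $D\geq1$ and $N\geq D+2$. There are an endomorphism $F$ of $\P^N$ of degree $>1$ and a one-dimensional family $Z$ of $D$-planes which has Zariski dense periodic members and is not preperiodic. If $N\geq D+3$, they can be chosen so that, for every $n\geq1$, a general member $V$ satisfies $\deg F^n(V)=2$.
\end{thm}

So the answer to Question \ref{q:degree} is yes in codimension one and no in each codimension $\geq3$. We do not settle codimension two completely. There, Theorem \ref{thm:main} gives a positive answer unless $Z$ is a curve whose sweep is a non-preperiodic hypersurface, that is, a counterexample to Zhang's original conjecture.

\section{Outline of the Paper}

In Section \ref{sec:prelim} we regard a generic sequence of points of small height as one point over an ultrapower of $\Qb$. The algebraically closed field it generates is called \emph{small}. This viewpoint is that of globally valued fields \cite{BDHS}. Transcendental coefficients are treated as parameters running through roots of unity, in the spirit of Moriwaki \cite{Mor00}.

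Section \ref{sec:proof} proves Theorem \ref{thm:main}. The key step is Theorem \ref{thm:modular}: two small fields are algebraically independent over their intersection. Like the arguments of Ullmo \cite{Ull98} and Zhang \cite{Zha98}, it compares equidistribution measures on products. Here the comparison forces a self-adjoint Markov operator to be a projection. Applied to fiber powers of the family, which are also used in \cite{DM24,Zho25}, this gives part (1).

A family then corresponds to a small subfield of $\overline{k(Y)}$, where $k$ is a field of definition. We show that such a subfield can fail to be periodic only in the presence of a semiabelian variety. One sufficiently general preperiodic member, together with the rigidity of homomorphisms, rules this out. In model-theoretic terms Theorem \ref{thm:modular} is a one-basedness statement. The way we extract groups and cosets from it is adapted from Hrushovski and Pillay \cite{HP87,Pil96}. Modularity was first applied to Manin--Mumford problems, through difference fields, by Hrushovski \cite{Hru01}.

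Section \ref{sec:counter} proves Theorem \ref{thm:counter}, and Section \ref{sec:class} proves Theorem \ref{thm:class}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Heights}
We use the adelic line bundles of Yuan and Zhang \cite{YZ} on quasi-projective varieties over $\Qb\subset\C$. Each is defined over a number field, and heights and intersection numbers are normalized to be independent of that field. Nef bundles are stable under sums and pull-backs. They have non-negative heights and intersection numbers, and continuous semipositive complex metrics. We write $L$ for the line bundle underlying $\oL$ and $\widetilde L$ for its geometric part.

In (H1)--(H3), $\oL$ and $\oM$ are nef on a variety $W$ of dimension $n$, and $\widetilde L^n>0$.

\begin{itemize}
\item[(H1)] \cite[\S5.3]{YZ} The essential minimum $e$ of $h_\oL$ on $W$ satisfies $\oL^{n+1}/(n+1)\leq e\,\widetilde L^n\leq\oL^{n+1}$.
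\item[(H2)] \cite[\S5.2]{YZ} If $\oL^{n+1}>(n+1)\oL^n\cdot\oM$, then $\oL-\oM$ is big. In particular $h_\oM\leq h_\oL$ on a dense open subset of $W$.
\item[(H3)] \cite[\S5.4]{YZ} The Galois orbits of a generic sequence with $h_\oL\to0$ equidistribute in $W(\C)$ towards the probability measure $c_1(\oL)^n/\widetilde L^n$.
\item[(H4)] \cite[Chapter 4]{YZ} Let $\pi:\mathcal V\to T$ be a flat projective morphism of varieties of relative dimension $D$, with $T$ normal, and let $\oL$ be nef on $\mathcal V$. The Deligne pairing $\oM$ of $D+1$ copies of $\oL$ is nef on $T$. It commutes with base change to normal varieties when the total space stays integral. For $\overline H$ nef on $T$, one has $\oM\cdot\overline H^{\dim T}=\oL^{D+1}\cdot(\pi^*\overline H)^{\dim T}$.
\item[(H5)] \cite[\S6.1]{YZ} For a family of endomorphisms of $\P^N$ of degree $>1$ over $T$, there is a nef adelic extension of $\cO(1)$ on $T\times\P^N$ whose height is the fiberwise canonical height.
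\end{itemize}

The measure in (H3) has continuous local potentials, so it gives no mass to proper subvarieties.

\subsection{Small Points and Small Fields}
Let $\U$ be the ultrapower of $\Qb$ along a non-principal ultrafilter on $\mathbb N$. It is an algebraically closed field. A point $a\in W(\U)$ is represented by a sequence $a_i\in W(\Qb)$. For $\oL$ nef, let $h_\oL(a)\in[0,\infty]$ be the limit of $h_\oL(a_i)$ along the ultrafilter.

We use the usual diagonal argument in the following form, called \emph{saturation}. Consider countably many conditions on $a$, each saying that $a$ lies in a constructible set defined over $\U$, or that $h_\oL(a_i)<\varepsilon$ for almost all $i$. If any finitely many of them have a common solution, then all of them do.

Let $k\subset\C$ be an algebraically closed field of finite transcendence degree $r\geq1$ over which $F$ is defined. Choose $t\in\A^r(\U)$ generic over $\Qb$ and represented by tuples of roots of unity. We identify $k$ with the algebraic closure of $\Qb(t)$ in $\U$.

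For a collection $a$ of points or subfields, $\gen a$ is the algebraic closure of $k(a)$ in $\U$. Below, $A,B,C,E,K$ denote algebraically closed fields between $k$ and $\U$. We put $A\vee B=\gen{A,B}$. We write $\td(a/K)$ for the transcendence degree of $\gen{K,a}$ over $K$, and $\td(a)=\td(a/k)$. Independence always means algebraic independence. The locus $\loc(a/K)$ is the $K$-variety with generic point $a$.

Let $\Def(A/B)$ be the least $C\subseteq B$ with $\td(A/C)=\td(A/B)$. It contains $A\cap B$. If $K\subseteq B$ and $A=\gen{K,a}$, it is the least algebraically closed extension of $K$ over which $\loc(a/B)$ is defined.

\begin{defn}
A \emph{small point} is a point $a\in W_a(\U)$ together with the following data:
\begin{itemize}
\item a variety $W_a$ over $\Qb$, projective over a dense open set $S\subseteq\A^r$, such that $a$ is generic over $\Qb$ and lies over $t$;
\item a nef adelic line bundle $\oL_a$ on $W_a$ such that $L_a$ is big on the generic fiber of $W_a\to S$ and $h_{\oL_a}(a)=0$.
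\end{itemize}
A field is \emph{small} if it equals $\gen a$ for a small point $a$.
\end{defn}

We shrink $S$ freely. We always add to $\oL_a$ the pull-back of the bundle defining the Weil height on $\P^r$. This keeps the height of $a$ zero and ensures $\widetilde L_a^{\,n}>0$, where $n=\dim W_a$. Since $\Qb$ is countable, $(a_i)$ has a generic subsequence with heights tending to zero. Hence $\oL_a^{\,n+1}=0$ by (H1), and (H3) provides a probability measure $\mu_a$ on $W_a(\C)$. It depends only on $(W_a,\oL_a)$.

If $a$ and $b$ are small, then so is $(a,b)$, on its closure $W_{(a,b)}$ in $W_a\times_SW_b$ with the bundle $\oL_a+\oL_b$. Bigness follows by writing multiples of $L_a$ and $L_b$ as ample plus effective. So joins of small fields are small, and $k$ is small. We may also \emph{enlarge} a small point $a$ so that $\Qb(a)$ becomes any given finite extension inside $\gen a$: normalize $W_a$ in that extension and pull back $\oL_a$.

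\begin{lem}\label{lem:vanish}
Let $a$ be small, $n=\dim W_a$, and $\oM$ nef on $W_a$. Then $h_\oM(a)=0$ if and only if $\oL_a^{\,n}\cdot\oM=0$.
\end{lem}

\begin{proof}
Write $\oL=\oL_a$. If $h_\oM(a)=0$, then $(\oL+\oM)^{n+1}=0$ by (H1), and all terms in the expansion are non-negative.

Conversely, suppose $\oL^n\cdot\oM=0$. Let $\oL_\varepsilon$ be obtained by scaling the archimedean metrics so that heights increase by $\varepsilon>0$. Then
\[
\oL_\varepsilon^{\,n+1}=(n+1)\varepsilon\widetilde L^n,\qquad \oL_\varepsilon^{\,n}\cdot\oM=n\varepsilon\widetilde L^{n-1}\cdot\widetilde M .
\]
Fix an integer $c>n\widetilde L^{n-1}\cdot\widetilde M/\widetilde L^n$. Applying (H2) to $c\oL_\varepsilon$ gives $h_\oM(a)\leq c\varepsilon$ for every $\varepsilon$.
\end{proof}

\begin{lem}\label{lem:measure}
Let $a,b$ be small and let $D$ be the relative dimension of $W_{(a,b)}\to W_b$. Then $\mu_{(a,b)}$ projects to $\mu_b$. Its conditional measure on almost every fiber is $c_1(\oL_a)^D$, restricted to that fiber and normalized to have mass one.
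\end{lem}

\begin{proof}
For all $m\geq1$, (H3) applies to $\oL_a+m\oL_b$ with one and the same sequence. So the top power of $c_1(\oL_a)+mc_1(\oL_b)$ is a multiple of $\mu_{(a,b)}$ for every $m$. The same then holds for each coefficient of this polynomial in $m$, in particular for $c_1(\oL_a)^D\wedge c_1(\oL_b)^{\dim W_b}$. By Fubini's formula, this measure is the integral of the fiber measures $c_1(\oL_a)^D$ against $c_1(\oL_b)^{\dim W_b}$. (The formula extends from smooth to continuous potentials by uniform approximation.) General fibers have the same $L_a$-degree, which is positive because they cover $W_a$ and $L_a$ is big and nef over $S$.
\end{proof}

\begin{defn}
A $k$-embedding $\tau:E\to\U$ of a small field is \emph{admissible} if $h_{\oL_b}(\tau b)=0$ for every small point $b$ with $\gen b\subseteq E$.
\end{defn}

Admissible embeddings send small subfields to small fields, and are stable under composition.

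\begin{lem}\label{lem:admissible}
If $E=\gen a$ with $a$ small, and a $k$-embedding $\tau:E\to\U$ satisfies $h_{\oL_a}(\tau a)=0$, then $\tau$ is admissible. In particular, the inverse of an admissible isomorphism is admissible.
\end{lem}

\begin{proof}
Let $b$ be small with $\gen b\subseteq E$. The map $W_{(a,b)}\to W_a$ is generically finite, so $(a,b)$ and $(\tau a,\tau b)$ are both small for the pull-back of $\oL_a$ alone. Apply Lemma \ref{lem:vanish} to each of them with $\oM=\oL_b$. Then $h_{\oL_b}(b)=0$ gives $h_{\oL_b}(\tau b)=0$.
\end{proof}

\begin{lem}\label{lem:extend}
Let $E$ and $K$ be small fields.
\begin{enumerate}
\item The field $\Def(E/K)$ is small.
\item Suppose $K\subseteq E$. Let $\tau:K\to\U$ be admissible, and let $E'\supseteq\tau K$ be countable. Then $\tau$ extends to an admissible embedding of $E$ whose image is independent from $E'$ over $\tau K$.
\end{enumerate}
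\end{lem}

\begin{proof}
Write $E=\gen a$ and $K=\gen b$ with $a,b$ small. Let $V=\loc(a/K)$ and $D=\dim V$. Let $c$ be the corresponding $K$-point of the Hilbert scheme of $W_a/S$, so that $\gen c=\Def(E/K)$. Let $T$ be the normalization of the closure of $c$ over $\Qb$, and $\pi:\mathcal V\to T$ the universal family. Let $\oM$ be the Deligne pairing of $D+1$ copies of $\oL_a$.

We first check that $M$ is big on the generic fiber of $T\to S$. Over the generic point of $S$, write $mL_a=L_0+\Delta$ with $L_0$ very ample and $\Delta$ effective. Since $\mathcal V$ dominates $W_a$, the class
\[
m^{D+1}M-\pi_*(L_0^{D+1})=\sum_{j=0}^D\pi_*\bigl(\Delta\cdot(mL_a)^j\cdot L_0^{D-j}\bigr)
\]
is pseudo-effective. The class $\pi_*(L_0^{D+1})$ is the pull-back of $\cO(1)$ under the generically injective Chow form map, so it is big.

After enlarging $b$ and modifying $W_b$ birationally, we may assume that $W_b$ is normal and that $b\mapsto c$ is a morphism $W_b\to T$. Then $W_{(a,b)}=\mathcal V\times_TW_b$. As $(a,b)$ is small, (H1) and (H4) give
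\[
\oM\cdot\oL_b^{\,\dim W_b}=\oL_a^{\,D+1}\cdot\oL_b^{\,\dim W_b}=0 .
\]
By Lemma \ref{lem:vanish}, $h_\oM(c)=0$. So $c$ is small, which proves (1).

For (2), represent $\tau c$ by a sequence $(c_i)$. For almost all $i$ the fiber $\mathcal V_{c_i}$ is integral, with $L_a$-degree $L_a^D\cdot V>0$. Also $(\oL_a|_{\mathcal V_{c_i}})^{D+1}=h_\oM(c_i)$ tends to $0$ along the ultrafilter, because $\tau$ is admissible. By (H1), so do the essential minima of these fibers. Saturation gives a point $a'$ of $\mathcal V_{\tau c}$ which is generic over $E'$ and has $h_{\oL_a}(a')=0$. Extend $\tau$ to $K(a)$ by $a\mapsto a'$, and then to $E$. The extension is admissible by Lemma \ref{lem:admissible}.
\end{proof}

\subsection{The Group Configuration}
We need Hrushovski's group configuration theorem \cite[Chapter 5, Theorem 4.5]{Pil96} for algebraically closed fields, where definable groups are algebraic.

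\begin{thm}[Hrushovski]\label{thm:config}
Let $A,B,C,A',B',C'$ be extensions of $K$ of transcendence degree $\delta\geq1$. Call the triples
\[
\{A,B,C\},\quad\{A,B',C'\},\quad\{A',B,C'\},\quad\{A',B',C\}
\]
\emph{lines}. Suppose that over $K$ the join of each line has transcendence degree $2\delta$, and the join of every other triple has transcendence degree $3\delta$. Then there are a connected algebraic group $G$ over $K$ and independent generic points $g,g'$ of $G$ with $A=\gen{K,g}$, $B=\gen{K,g'}$ and $C=\gen{K,gg'}$.
\end{thm}

The theorem is usually stated after adjoining to $K$ parameters independent from the six fields. These can be specialized into $K$. Indeed, the conclusion, with fixed finite correspondences witnessing it, is a constructible condition on the parameters. It holds on a dense open subset of their locus over $K$, and this subset has a $K$-point because $K$ is algebraically closed.

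\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The Modular Law}

\begin{thm}\label{thm:modular}
If $A$ and $B$ are small fields, then $\Def(A/B)=A\cap B$. Hence $A\cap B$ is small and
\[
\td(A\vee B)+\td(A\cap B)=\td(A)+\td(B).
\]
\end{thm}

\begin{proof}
Write $A=\gen a$ and $B=\gen b$ with $a,b$ small. Enlarge them so that $\Qb(a)$ and $\Qb(b)$ are algebraically closed in $\Qb(a,b)$; this does not change $\Qb(a,b)$. Both projections of $W=W_{(a,b)}$ then have geometrically integral generic fibers. Denote the fibers by $W(x,\cdot)\subseteq W_b$ and $W(\cdot,y)\subseteq W_a$.

Put $a_0=a$ and $b_0=b$. Using Lemma \ref{lem:extend}(2), choose successively points of height zero
\[
a_{n+1}\in W(\cdot,b_n),\qquad b_{n+1}\in W(a_{n+1},\cdot),
\]
each generic in its fiber over all earlier points. Any two consecutive points form a generic point of $W$.

Define the conditional expectation operator $\Pi:L^2(\mu_a)\to L^2(\mu_b)$ by
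\[
(\Pi\varphi,\psi)=\int\varphi(x)\overline{\psi(y)}\,d\mu_{(a,b)}(x,y),
\]
and put $\Theta=\Pi^*\Pi$. Consider the measure of the small point $(a_0,b_0,\dots,a_n,b_n)$. By Lemma \ref{lem:measure}, the conditional law of each coordinate given the earlier ones is the normalized Monge--Amp\`ere measure on the fiber of $W$ over the preceding coordinate. So the coordinates form a Markov chain whose transitions are the two disintegrations of $\mu_{(a,b)}$. Therefore
\begin{equation}\label{eq:markov}
\int\varphi(x)\overline{\psi(y)}\,d\mu_{(a_0,b_n)}(x,y)=(\Pi\Theta^n\varphi,\psi).
\end{equation}

Let $X_n=W_{(a_0,b_n)}\subseteq W_a\times_SW_b$. The point $b_{n+1}$ is generic over $\gen{a_0,a_{n+1}}$ in the irreducible fiber $W(a_{n+1},\cdot)$, and this fiber contains $b_n$. So $X_n\subseteq X_{n+1}$. These varieties are irreducible, hence $X_n=X_{n+1}$ for some $n$. The measure $\mu_{(a_0,b_n)}$ is determined by $X_n$ and $\oL_a+\oL_b$. Thus \eqref{eq:markov} gives $\Pi\Theta^n=\Pi\Theta^{n+1}$, and so $\Theta^{n+1}(1-\Theta)=0$.

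Since $\Theta$ is self-adjoint, it follows that $\Theta^2=\Theta$. Then
\[
\|\Pi(1-\Theta)\varphi\|^2=\bigl(\Theta(1-\Theta)\varphi,(1-\Theta)\varphi\bigr)=0,
\]
so $\Pi\Theta=\Pi$. By \eqref{eq:markov}, $\mu_{(a_0,b_1)}=\mu_{(a,b)}$. The first measure does not charge proper subvarieties of $X_1$, so $X_1=W$.

We have shown that $a_0\in W(\cdot,b_1)$. By symmetry and transitivity of independence, $a_0$ is generic in $W(\cdot,b_0)$ over $\gen{b_0,a_1,b_1}$. Hence $W(\cdot,b_0)\subseteq W(\cdot,b_1)$, and these irreducible varieties of the same dimension are equal. Their Hilbert point $c$ is rational over both $\gen{b_0}$ and $\gen{b_1}$. As $b_0$ and $b_1$ are independent over $\gen{a_1}$, it is rational over $\gen{a_1}$.

Now $c$ is a rational function of $b_0$, and $(a_1,b_0)$ and $(a_0,b_0)$ are both generic in $W$. So $c$ is also rational over $\gen{a_0}=A$. Thus $\Def(A/B)=\gen c\subseteq A\cap B$, and equality follows. This field is small by Lemma \ref{lem:extend}(1), and the formula restates $\td(A/B)=\td(A/A\cap B)$.
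\end{proof}

\subsection{Group Points}
In this subsection $K$ is a small field. For a connected commutative algebraic group $G$, let $G^\sa$ be its quotient by the maximal vector subgroup. It is a semiabelian variety. We write $g^\sa$ for the image of $g\in G$.

\begin{defn}
Let $G$ be a connected commutative algebraic group over $K$. A point $g\in G(\U)$ is a \emph{group point over $K$} if there is a \emph{witness} $g'\in G(\U)$, generic over $\gen{K,g}$, such that $\gen{K,g}$, $\gen{K,g'}$ and $\gen{K,g+g'}$ are small.
\end{defn}

\begin{lem}\label{lem:grouppoint}
Let $g$ be a group point over $K$.
\begin{enumerate}
\item If $\tau$ is admissible on $\gen{K,g}$, then $\tau g$ is a group point over $\tau K$.
\item The point $g$ is a group point over every small field containing $K$. A finite tuple of group points over $K$ is a group point of the product group.
\item The variety $\loc(g/K)$ is a coset of a connected algebraic subgroup.
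\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:extend}(2) to $\gen{K,g}\subseteq\gen{K,g,g'}$. Extending $\tau$ proves (1). Extending the identity shows that the witness can be taken generic over any given countable field. Since joins of small fields are small, (2) follows.

For (3), let $V=\loc(g/K)$, $A=\gen{K,g+g'}$ and $B=\gen{K,g'}$. Then $\loc(g+g'/B)=V+g'$. So $\Def(A/B)$ has transcendence degree $\dim G-\dim\Stab(V)$ over $K$. By Theorem \ref{thm:modular} this number equals
\[
\td(A/K)+\td(B/K)-\td(A\vee B/K)=2\dim G-(\dim G+\dim V).
\]
Hence $\dim\Stab(V)=\dim V$.
\end{proof}

A \emph{triangle over $K$} consists of three small extensions of $K$ of the same transcendence degree $\delta\geq1$ which are pairwise independent over $K$ and whose join has transcendence degree $2\delta$ over $K$.

\begin{lem}\label{lem:triangle}
If $\{A,B,C\}$ is a triangle over $K$, there is a group point $g\in G(A)$ over $K$ with $g^\sa\notin G^\sa(K)$.
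\end{lem}

\begin{proof}
Transcendence degrees in this proof are over $K$.

\emph{Existence of the group.} By Lemma \ref{lem:extend}(2), take an admissible copy $\{A,B',C'\}$ of the triangle, fixing $A$ and independent from $A\vee B$ over $A$. The join $E$ of the five fields has transcendence degree $3\delta$. Any three of $B,C,B',C'$ generate $E$, so they are independent. Put
\[
A'=(B\vee C')\cap(B'\vee C).
\]
By Theorem \ref{thm:modular}, $A'$ is small of transcendence degree $\delta$. It meets each of $B,C,B',C'$ in $K$, and so it is independent from each of them. Thus on each line of Theorem \ref{thm:config}, the join of any two fields has transcendence degree $2\delta$ and contains the third.

Any other triple has two fields on a common line. Its join contains that line and a fourth field, hence all six fields. So Theorem \ref{thm:config} applies and gives $G$, $g$, $g'$, with $\dim G=\delta$.

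\emph{Commutativity.} Take an admissible copy $(g_1,g_1')$ of $(g,g')$, fixing $C$ and independent from $A\vee B$ over $C$. Then $g,g',g_1$ are independent generic points, and $g_1'=g_1^{-1}gg'$. The fields $E_1=\gen{K,g,g_1'}$ and $E_2=\gen{K,g_1,g'}$ are small. By Theorem \ref{thm:modular}, $\Def(E_1/E_2)$ has transcendence degree $2\delta+2\delta-3\delta=\delta$.

On the other hand, $\loc(g,g_1'/E_2)$ is the graph of $y\mapsto g_1^{-1}yg'$. This graph determines $(g_1,g')$ exactly up to simultaneous multiplication by a central element. So the center of $G$ has dimension $2\delta-\delta=\dim G$, and $G$ is commutative. Hence $g$ is a group point with witness $g'$.

\emph{The group is not a vector group.} Suppose that $\chi:G\to\mathbb G_a$ is a nonzero homomorphism over $K$. Then $\xi_1=\chi(g)$, $\xi_2=\chi(g')$ and $\xi_3=\xi_1+\xi_2$ are transcendental over $K$. Choose small generators $a_1,a_2,a_3$ of $A,B,C$ with $\xi_i\in\Qb(a_i)$. Choose a small generator $c$ of $K$ such that each $\loc(a_i/K)$ is defined over $\Qb(c)$.

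For $i\neq j$, independence shows that the general fibers of $W_{(a_i,a_j,c)}\to W_{(a_j,c)}$ are the corresponding fibers of $W_{(a_i,c)}\to W_c$, and these are irreducible. Condition $\mu_{(a_1,a_2,a_3,c)}$ on a typical value of $c$. By Lemma \ref{lem:measure}, the $\xi_i$ become pairwise independent complex random variables without atoms. Their characteristic functions satisfy $\varphi_3=\varphi_1\varphi_2$ and $\varphi_1=\varphi_3\overline{\varphi_2}$. So $|\varphi_2|=1$ near the origin, and $\xi_2$ is almost surely constant. This is a contradiction.

Hence $G^\sa\neq0$, and its generic point $g^\sa$ is not a $K$-point.
\end{proof}

An \emph{atom over $K$} is a minimal small field strictly containing $K$. By Theorem \ref{thm:modular}, an atom is either contained in a given small field $B\supseteq K$, or meets $B$ in $K$ and is independent from $B$ over $K$.

\begin{lem}\label{lem:atom}
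Let $\tau$ be an admissible automorphism of a small field $\Omega\supseteq K$ with $\tau K=K$. An atom $A\subseteq\Omega$ over $K$ with infinite $\tau$-orbit belongs to a triangle over $K$.
\end{lem}

\begin{proof}
The fields in the orbit are atoms of the same transcendence degree $\delta$ over $K$. Since $\td(\Omega)<\infty$, the orbit contains a minimal subset $A_1,\dots,A_n$ which is dependent over $K$. Distinct atoms are independent, so $n\geq3$. Each $A_i$ lies in the join of the others, so the total join has transcendence degree $(n-1)\delta$ over $K$. By Theorem \ref{thm:modular},
\[
C=(A_1\vee A_2)\cap(A_3\vee\dots\vee A_n)
\]
is small, of transcendence degree $2\delta+(n-2)\delta-(n-1)\delta=\delta$ over $K$. By minimality it is independent from $A_1$ and from $A_2$. So $\{A_1,A_2,C\}$ is a triangle in $\Omega$, and a power of $\tau$ carries $A_1$ to $A$.
\end{proof}

\subsection{The Dimension of the Sweep}
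Let $Z$ be as in Theorem \ref{thm:main}. Preperiodic points of $F$ are defined over $k$, and they are Zariski dense in every preperiodic subvariety by \cite[Theorem 5.1]{Fak03}. So the preperiodic members, and therefore $Z$ and $Y$, are defined over $k$.

Spread $F$ out to a family over a finite cover $S'$ of $S$, with generic point $s\in S'(k)$ above $t$. Let $\oL_F$ be given by (H5), and put $\hat h(y)=h_{\oL_F}(s,y)$ for $y\in\P^N(\U)$. Then $\hat h\circ F=d\hat h$. If $y$ is preperiodic, then almost every $y_i$ is preperiodic for $F_{s_i}$, so $\hat h(y)=0$. Whenever $\hat h(y)=0$, the pair $(s,y)$ is a small point generating $\gen y$.

\begin{prop}\label{prop:generic}
There are a generic point $z\in Z(\U)$ over $k$ and a generic point $x\in V_z(\U)$ over $\gen z$ such that $\hat h(x)=0$ and $\gen z$ is a small subfield of $\gen x$.
\end{prop}

\begin{proof}
Let $m=\dim Z$. Consider the variety of tuples $(z,x_0,\dots,x_m)$ with $z$ in a suitable dense open subset of $Z$ and all $x_j\in V_z$. The tuples with all $x_j$ preperiodic are Zariski dense in it. By saturation, it has a generic point over $k$ with $\hat h(x_j)=0$ for all $j$.

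Put $B_j=\gen{x_1,\dots,x_j}$. If $\td(z/B_{j+1})=\td(z/B_j)$, then $x_{j+1}$ is independent from $z$ over $B_j$. In that case $V_z=\loc(x_{j+1}/\gen{B_j,z})$ is defined over $B_j$, and $\td(z/B_j)=0$. So $\td(z/B_j)$ decreases strictly until it vanishes, and $\gen z\subseteq B_m$.

Take $x=x_0$. Then $V_z=\loc(x/B_m)$, and Theorem \ref{thm:modular} gives
\[
\gen z=\Def(\gen x/B_m)=\gen x\cap B_m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,\textup{(1)}]
The point $x$ is generic in $Y$, so $\dim Y=\td(x)=\td(z,x)=\dim Z+D$.
\end{proof}

\begin{rmk}
For $F$ and $Z$ over $\Qb$, the same proof gives (1) as soon as the members of essential minimum $<\varepsilon$ are dense for every $\varepsilon>0$. Take a subvariety $V$ of an abelian variety with essential minimum zero, and let $Z$ be the family of its translates. The formula then reads $\dim\Stab(V)=\dim V$. So this version of (1) contains the theorem of Ullmo and Zhang \cite{Ull98,Zha98}.
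\end{rmk}

\subsection{Invariance of the Family}

\begin{proof}[Proof of Theorem \ref{thm:main}\,\textup{(2)} and \textup{(3)}]
The sweep of $F^n(Z)$ is $F^n(Y)$, so $Y$ is preperiodic if $Z$ is.

Suppose that $Y$ is preperiodic. For (2), we may replace $Z$ by a forward image and $F$ by an iterate so that $F(Y)=Y$. For (3), the periodic members lie in the closed set $\bigcup_{n\geq1}F^n(Y)$. So $Y$ is periodic, and replacing $F$ by an iterate suffices. We now assume $F(Y)=Y$.

Take $z,x$ from Proposition \ref{prop:generic} and put $K=\gen z\subseteq\Omega=\gen x$. We identify $k(Y)$ with $k(x)$. We will construct an automorphism of $\Omega$ from one preperiodic member and show that a power of it preserves $K$. All auxiliary data are fixed before that member is chosen.

\medskip\noindent\emph{Step 1: finitely many group points.}
Put $K_0=k$, and let $K_{i+1}$ be the join of all atoms over $K_i$ contained in $K$. Since $\td(K)<\infty$, the field $K_{i+1}$ is the join of a finite set $\mathcal A_i$ of such atoms, hence is small, and $K_l=K$ for some $l$. For each $A\in\mathcal A_i$ that belongs to a triangle over $K_i$, fix a group point $g_A\in G_A(A)$ over $K_i$ as in Lemma \ref{lem:triangle}.

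Among all group points $g$ over $K$ with coordinates in $\Omega$, choose one maximizing $\td(g^\sa/K)$. By Lemma \ref{lem:grouppoint}(3), a translate $u$ of $g^\sa$ by a $K$-point is a generic point of a semiabelian variety $H$ over $K$.

Now let $g\in G(\Omega)$ be any group point over $K$. By Lemma \ref{lem:grouppoint}(2) and (3), $\loc(u,g^\sa/K)$ is a coset of a connected subgroup of $H\times G^\sa$. By maximality this subgroup projects to $H$ by an isogeny. Hence
\begin{equation}\label{eq:linear}
m\,g^\sa=\phi(u)+\kappa
\end{equation}
for some integer $m\geq1$, some homomorphism $\phi:H\to G^\sa$ over $K$, and some $\kappa\in G^\sa(K)$.

\medskip\noindent\emph{Step 2: choice of a member.}
By a \emph{good model} of a semiabelian variety we mean a model which is an extension of an abelian scheme by a split torus. Choose finitely generated $k$-algebras $P\subseteq K$ and $Q\subseteq\Omega$, with $P\subseteq Q$, such that:
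\begin{itemize}
\item[(a)] $z\in Z(P)$ and $x\in Y(Q)$;
\item[(b)] $H$ has a good model $\mathcal H$ over $P$, and $u\in\mathcal H(Q)$;
\item[(c)] for each chosen $g_A$ with $A\in\mathcal A_i$, the group $G_A^\sa$ has a good model $\mathcal G_A$ over a finitely generated subalgebra $P_A\subseteq P\cap K_i$, and $g_A^\sa\in\mathcal G_A(P)$;
\item[(d)] $Q$ is flat over $P$ with geometrically integral fibers;
\item[(e)] for every closed point $p\in\Spec P$, the cycle $z(p)$ is integral, and the fiber of $\Spec Q$ over $p$ dominates $V_{z(p)}$ through $x$ and $\mathcal H_p$ through $u$.
\end{itemize}
Conditions (a)--(c) hold once $P$ and $Q$ are large enough. Adjoin to both algebras generators of the field $K\cap\Frac Q$. Then (d) and (e) hold at the generic point of $\Spec P$, so they hold everywhere after inverting one element of $P$.

Let $Y^\circ\subseteq Y$ be a dense smooth affine open set such that all elements of $Q$ are integral over $\cO(Y^\circ)$. Since $\Spec P$ dominates $Z$, we can choose a closed point $p$ such that $V=V_{z(p)}$ meets $Y^\circ$ and is preperiodic. In case (3) we choose $V$ periodic.

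Extend $p:P\to k$ to a $k$-valued place of $K$, with valuation ring $\cO_K$. By (d), and since $K$ is algebraic over $\Frac P$, the ring $Q\otimes_P\cO_K$ embeds in $\Omega$. Extend its surjection onto the domain $Q\otimes_Pk$ to a place $\rho$ of $\Omega$, with valuation ring $\cO$. Then $\cO\cap K=\cO_K$. By (e), $\rho(x)$ is generic in $V$ and $\rho(u)$ is generic in $\mathcal H_p$, both over $k$.

\medskip\noindent\emph{Step 3: an automorphism fixing the member.}
Let $Y^\nu$ be the normalization of $Y$, and let $\widehat Y$ be the normalization of $Y$ in $\Omega$. Extend $x\mapsto F(x)$ to a $k$-automorphism of $\Omega$. Since $F|_Y$ is finite, this induces an automorphism $\widehat F$ of the scheme $\widehat Y$. It lies over the endomorphism of $Y^\nu$ induced by $F$.

Let $\hat v\in\widehat Y$ be the center of $\rho$. Its image $v\in Y^\nu$ is the only point above the generic point of $V$. As $Y^\nu\to Y$ is finite, $F^a(v)=F^b(v)$ for some $b>a\geq0$, and we can take $a=0$ if $V$ is periodic. The group $\mathrm{Gal}(\Omega/k(x))$ acts transitively on the fibers of $\widehat Y\to Y^\nu$. So $\gamma\widehat F^b(\hat v)=\widehat F^a(\hat v)$ for some $\gamma$ in this group.

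The automorphism $\widehat F^{-a}\gamma\widehat F^b$ of $\widehat Y$ fixes $\hat v$. The induced automorphism $\tau$ of $\Omega$ satisfies $\tau(F^a(x))=F^b(x)$, and therefore
\begin{equation}\label{eq:tau}
\tau^j(F^a(x))=F^{a+j(b-a)}(x)\qquad(j\geq1).
\end{equation}
Since $\Omega=\gen{F^a(x)}$ and $\hat h(F^a(x))=\hat h(F^b(x))=0$, Lemma \ref{lem:admissible} shows that $\tau$ is admissible.

Let $(R,\mathfrak m)$ be the local ring of $\widehat Y$ at $\hat v$. It is dominated by $\cO$, and it contains $Q$ by the choice of $Y^\circ$. So $P\subseteq k+\mathfrak m$. As $\tau$ preserves $k+\mathfrak m$, we obtain
\begin{equation}\label{eq:const}
\tau^j(P)\subseteq\cO\quad\text{and}\quad\rho(\tau^j(P))\subseteq k\qquad(j\geq1).
\end{equation}

\medskip\noindent\emph{Step 4: a power of $\tau$ preserves $K$.}
We show by induction on $i$ that a positive power of $\tau$ preserves $K_i$. This is clear for $i=0$. Let $\sigma$ be such a power for $K_i$. By Lemma \ref{lem:atom}, after replacing $\sigma$ by a power, it preserves each $A\in\mathcal A_i$ that belongs to no triangle over $K_i$.

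Let $A$ be any other element of $\mathcal A_i$, and put $g=\sigma g_A$. By Lemma \ref{lem:grouppoint}, $g$ is a group point over $K_i$, hence over $K$. So it satisfies a relation \eqref{eq:linear}. We claim that $\phi=0$.

By \eqref{eq:const}, $\sigma(P_A)\subseteq K_i\cap\cO\subseteq\cO_K$. Transporting $\mathcal G_A$ by $\sigma$ thus gives a good model $\mathcal G$ over $\cO_K$ of the target of $\phi$. By (c) and \eqref{eq:const}, $g^\sa$ lies in $\mathcal G(\cO)$ and reduces to a $k$-point.

A homomorphism between the generic fibers of two semiabelian schemes over a normal noetherian domain extends to the schemes \cite[Chapter I, Proposition 2.7]{FC90}. Applying this over a normal finitely generated subalgebra of $\cO_K$, we extend $\phi$ to $\mathcal H_{\cO_K}\to\mathcal G$. Then $\kappa=mg^\sa-\phi(u)$ lies in $\mathcal G(\cO)\cap\mathcal G(K)=\mathcal G(\cO_K)$. So $\kappa$ also reduces to a $k$-point.

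Reducing \eqref{eq:linear}, we see that the special fiber of $\phi$ sends the generic point $\rho(u)$ of $\mathcal H_p$ to a $k$-point. Hence it is zero. For every $n$, the $n$-torsion of a good model is finite \'etale over the base. So $\phi$ kills the torsion of $H$, which is Zariski dense. This proves the claim.

It follows that $g^\sa$ is a $K$-point. It is also rational over $\sigma A$, and it is not rational over $K_i$. So the atom $\sigma A$ meets $K$ in a field larger than $K_i$. Therefore $\sigma A\subseteq K$, and so $\sigma A\subseteq K_{i+1}$. We conclude that $\sigma K_{i+1}\subseteq K_{i+1}$. Equality holds by transcendence degree, which completes the induction.

\medskip\noindent\emph{Step 5: conclusion.}
Choose $j\geq1$ with $\tau^jK=K$, and put $b'=a+j(b-a)$. For every $n$ we have $F^n(V_z)=\loc(F^n(x)/K)$. By \eqref{eq:tau}, $\tau^j$ sends the Chow point of $F^a(V_z)$ to that of $F^{b'}(V_z)$. These are generic points of $F^a(Z)$ and $F^{b'}(Z)$ over $k$, and $\tau$ fixes $k$. Hence $F^a(Z)=F^{b'}(Z)$, with $a=0$ in case (3).
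\end{proof}

\section{Failure of Degree Stabilization}\label{sec:counter}

We start from the complex multiplication phenomenon of \cite{GTZ11}. We then map the resulting system to $\P^4$ in a way that folds exactly the lines of one non-preperiodic family.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\theta=(1+\sqrt{-7})/2$, so that $\theta\bar\theta=2$, and let $E=\C/\Z[\theta]$. Multiplication by $\theta$ and by $\bar\theta$ induce quadratic Latt\`es maps $f_1$ and $f_2$ on $E/\{\pm1\}=\P^1$. The images of torsion points of odd order are periodic for both. Since $\theta$ and $\bar\theta$ generate distinct prime ideals, $\bar\theta/\theta$ is not a root of unity. In particular $f_1^n\neq f_2^n$ for all $n\geq1$.

\emph{Lines in $\P^3$.} Choose homogeneous lifts $\tilde f_1,\tilde f_2$ to $\C^2$. For $\xi=(\xi_1,\xi_2)\in\C^2\times\C^2$, put
\[
\Psi(\xi)=(\tilde f_1(\xi_1),\tilde f_2(\xi_2)).
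\]
This defines an endomorphism of $\P^3$ of degree $2$. For $s,t\in\P^1$ with lifts $\tilde s,\tilde t$, let $\ell_{s,t}$ be the line $\{[\lambda\tilde s:\mu\tilde t]\}$. Then $\Psi(\ell_{s,t})=\ell_{f_1(s),f_2(t)}$. So the one-dimensional family $\{\ell_{t,t}\}$ has infinitely many periodic members.

Its $n$-th image is parametrized by the image in $\P^1\times\P^1$ of the elliptic curve in $E^2$ through the origin with slope $(\bar\theta/\theta)^n$. No two of these slopes agree up to sign. So the family is not preperiodic.

\emph{Lines in $\P^4$.} Let $q(\xi)=\det(\xi_1,\xi_2)$, and consider the finite morphism
\[
\alpha:\P^3\to\P^4,\qquad[\xi]\mapsto[\Psi(\xi):q(\xi)].
\]
Its image is a hypersurface of degree dividing $8$ which does not contain $[0:0:0:0:1]$. Let $\Phi(\xi,w)$ be a form of degree $8$ with this zero set. Define
\[
F[\xi:w]=\bigl[\Psi^3(\xi):q(\Psi^2(\xi))+\Phi(\xi,w)\bigr],
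\]
where the exponents denote iterates. All five coordinates have degree $8$. They have no common zero, because $\Psi^3(\xi)=0$ forces $\xi=0$, and $\Phi(0,1)\neq0$. So $F$ is an endomorphism of $\P^4$. Since $\Phi\circ\alpha=0$, we have $F\circ\alpha=\alpha\circ\Psi^3$.

The curves $C_{s,t}=\alpha(\ell_{s,t})$ therefore satisfy $F^n(C_{s,t})=C_{f_1^{3n}(s),f_2^{3n}(t)}$. They are parametrized by
\[
[\lambda:\mu]\longmapsto\bigl[\lambda^2\tilde f_1(\tilde s):\mu^2\tilde f_2(\tilde t):\lambda\mu\det(\tilde s,\tilde t)\bigr].
\]
So $C_{s,t}$ is a line if $s=t$ and a smooth conic otherwise.

The lines $C_{t,t}$ form a one-dimensional family with infinitely many periodic members. It is not preperiodic, because $C_{s,t}$ projects from $[0:0:0:0:1]$ onto $\Psi(\ell_{s,t})$. For each $n\geq1$, we have $f_1^{3n}(t)\neq f_2^{3n}(t)$ for all but finitely many $t$. For these $t$ the curve $F^n(C_{t,t})$ is a conic.

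\emph{Other dimensions.} Given an example on $\P^N$ of degree $d$, pass to the endomorphism $[y:w']\mapsto[F(y):w'^d]$ of $\P^{N+1}$. Keeping the members inside $\{w'=0\}$ raises the codimension by one. Replacing them by their cones with vertex $[0:\dots:0:1]$ raises $D$ by one and keeps the codimension. Both operations preserve degrees and commute with taking images. This gives all the stated pairs $(D,N)$.
\end{proof}

\section{Endomorphisms with Infinitely Many Periodic Hypersurfaces of Bounded Degree}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Clearly (2) implies (1). Assume (1). For some $e$, the closure in $|\cO(e)|$ of the set of preperiodic hypersurfaces of degree $e$ has a positive-dimensional component. By Corollary \ref{cor:hyp} this component is a preperiodic curve. One of its forward images is periodic, which gives (3).

Assume (3), and replace $F$ by an iterate, still of degree denoted $d$, so that $F(Z)=Z$. Let $\nu:Z^\nu\to Z\subseteq|\cO(e)|$ be the normalization. There is a morphism $f:Z^\nu\to Z^\nu$ such that
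\[
F_*\nu(z)=d^{N-1}\nu(f(z))
\]
as divisors. On linear systems, $F_*$ is the norm map of a finite flat morphism of degree $d^N$, so it pulls $\cO(1)$ back to $\cO(d^N)$. Multiplication of divisors by $d^{N-1}$ pulls $\cO(1)$ back to $\cO(d^{N-1})$. Comparing degrees on $Z^\nu$ gives $\deg f=d\geq2$.

So $Z^\nu$ has genus at most one, and $f$ has infinitely many periodic points. All but finitely many of them correspond to irreducible reduced divisors. These are periodic hypersurfaces of degree $e$, which proves (2).
\end{proof}

\end{document}
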